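\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\1}{\mathbf 1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Wave operators for $L^2$ potentials in the plane]{Modified wave operators for square integrable potentials in the plane}
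\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the operator $-\Delta+V$ in $L^2(\bbR^2)$ with a real potential $V\in L^2(\bbR^2)$. This is the endpoint of the Cook--Kuroda criterion, and the ordinary wave operators need not exist. We prove that modified wave operators exist for every such $V$, with no assumption on smoothness, sign, oscillation or pointwise decay. The modifier is explicit: it is the integral of $V$ along rays, where at radius $r$ only the angular frequencies up to $\sqrt r$ are retained. Without this truncation the statement is false.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec.a}

\subsection{Overview}

Consider the operators
\begin{equation}
H_0=-\Delta,\qquad H=-\Delta+V\qquad\text{in }L^2(\bbR^2),
\label{a1}
\end{equation}
where all that is known about the potential is
\begin{equation}
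V=\overline V\in L^2(\bbR^2).
\label{a2}
\end{equation}
Both are self-adjoint on the Sobolev space $H^2(\bbR^2)$. We ask whether every free motion, after a correction of its phase, is the large time asymptotics of a solution of $i\partial_tu=Hu$.

In three dimensions this question goes back to the beginning of mathematical scattering theory. Cook \cite{Cook} proved that for $V\in L^2(\bbR^3)$ the wave operators
\begin{equation}
W_\pm(H,H_0)=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\label{a3}
\end{equation}
exist, so that no correction is needed. Kuroda \cite{Kuroda} extended this to $\bbR^d$ under the condition
\begin{equation}
\int_{\bbR^d}V(x)^2(1+\abs x)^{2-d+\eps}dx<\infty\quad\text{for some }\eps>0.
\label{a4}
\end{equation}
In the plane, \eqref{a2} is the excluded case $\eps=0$. It admits long range potentials, and the limits \eqref{a3} may fail to exist. The classical long range theory does not apply either, because it requires decay of the derivatives of $V$.

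We show that the answer under the sole assumption \eqref{a2} is positive, and we identify the correction.

\subsection{Existence of modified wave operators}

Let $\bbT$ be the unit circle; we identify its points with their polar angles. Expand the potential as
$$
V(r\cos\theta,r\sin\theta)=\sum_{m\in\bbZ}V_m(r)e^{im\theta}
$$
and define the real trigonometric polynomials
\begin{equation}
\Phi_R(\theta)=\Phi_R[V](\theta)=\int_1^R\sum_{m^2\leq r}V_m(r)e^{im\theta}\,dr,\qquad R\geq1.
\label{a5}
\end{equation}
With $D=-i\nabla$, the modified free evolution is the unitary Fourier multiplier
\begin{equation}
U(t)=\exp\Bigl(-itH_0\mp i\,\frac{\Phi_{\abs t}(\pm D/\abs D)}{2\abs D}\Bigr),\qquad \pm t\geq1.
\label{a6}
\end{equation}
Below $\wh\psi$ is the unitary Fourier transform of $\psi$.

\begin{theorem}\label{thm.a1}
Assume \eqref{a1}, \eqref{a2}.
\begin{enumerate}[\rm (i)]
\item
The limits
$$
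\Omega_\pm=\slim_{t\to\pm\infty}e^{itH}U(t)
$$
exist on all of $L^2(\bbR^2)$. They are isometries, and $e^{isH}\Omega_\pm=\Omega_\pm e^{isH_0}$ for $s\in\bbR$.
\item
For every $\psi\in L^2(\bbR^2)$, as $t\to+\infty$,
$$
(e^{-itH}\Omega_+\psi)(x)=\frac1{2it}\exp\Bigl(\frac{i\abs x^2}{4t}-\frac{it}{\abs x}\Phi_t\Bigl(\frac x{\abs x}\Bigr)\Bigr)\wh\psi\Bigl(\frac x{2t}\Bigr)+o(1)\quad\text{in }L^2(\bbR^2).
$$
\end{enumerate}
\end{theorem}

In particular, $H$ has a part unitarily equivalent to $H_0$. If $\Phi_R$ converges in measure on $\bbT$, then the ordinary wave operators \eqref{a3} exist.

Two examples explain the form of \eqref{a6}. For a real trigonometric polynomial $P$ and $S>1$, put
\begin{equation}
V_{P,S}(x)=\frac{P(x/\abs x)}{\abs x\log S}\,\1_{\{S<\abs x<S^2\}}.
\label{a7}
\end{equation}
The integral of $V_{P,S}$ along the ray with direction $\theta$ is $P(\theta)$, while
\begin{equation}
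\norm{V_{P,S}}_{L^2(\bbR^2)}^2=\norm P_{L^2(\bbT)}^2/\log S.
\label{a8}
\end{equation}
Let $S_j=2^{4^j}$, $t_j=S_j^3$ and $V=\sum_{j\geq1}V_{P_j,S_j}$ with $\abs{P_j}\leq1$. Then $V\in L^2(\bbR^2)$.
\begin{enumerate}[(a)]
\item
\emph{A modification is needed.} Take $P_j=(-1)^{j+1}$. Then $\Phi_{t_j}$ alternates between $1$ and $0$. By the theorem, $e^{itH}e^{-itH_0}\psi$ has the limit points $\Omega_+\psi$ and $\Omega_+e^{i/(2\abs D)}\psi$. They are distinct whenever $\psi\neq0$.
\item
\emph{The truncation in \eqref{a5} is needed.} Take $P_{2l-1}=-P_{2l}=\cos(2S_{2l}\theta)$. Then $\Phi_R\equiv0$, so the limits \eqref{a3} exist. For fixed $\xi\neq0$ and large $j$, Dollard's phase $\int_0^{t_j}V(2s\xi)ds$ equals $0$ if $j$ is even and $P_j(\xi/\abs\xi)/(2\abs\xi)$ if $j$ is odd. The norms $\norm{(e^{-iP_j/(2\abs\xi)}-1)\wh\psi}$ have a positive limit for $\psi\neq0$. Hence Dollard's modified wave operator exists on no non-zero vector.
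\end{enumerate}

\subsection{Small potentials with large support}

Theorem~\ref{thm.a1} will be deduced from a statement about compactly supported potentials, uniform in the size of the support. For $\rho\geq1$, let $\calV(\rho)$ be the set of real $V$ such that
$$
\norm V_{L^2}\leq1/\rho,\qquad\norm V_{L^\infty}\leq1/\rho,\qquad V(x)=0\ \text{ for }\abs x\leq\rho.
$$
If $V$ is bounded and has compact support, then $\Phi_R$ equals a fixed polynomial $\Phi_\infty$ for large $R$, and we define the isometry
$$
\Omega[V]=W_+(H_0+V,H_0)\exp\Bigl(-i\,\frac{\Phi_\infty(D/\abs D)}{2\abs D}\Bigr).
$$

\begin{theorem}\label{thm.a2}
For every $\psi\in L^2(\bbR^2)$ and $\eps>0$ there is $\rho\geq1$ such that
$$
\norm{\Omega[V]\psi-\psi}\leq\eps
$$
for all compactly supported $V\in\calV(\rho)$.
\end{theorem}

By \eqref{a8}, the phase $\Phi_\infty$ can be arbitrarily large on $\calV(\rho)$. So the theorem does not follow from convergence of the Born series.

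\subsection{Discussion}

Modified wave operators were introduced by Dollard \cite{Dollard}. Their existence in several dimensions is known when $V$ is the sum of a short range term and a term with decaying derivatives; see H\"ormander \cite{Hormander} and the book \cite{DG}. The earlier result closest to ours is due to Denisov \cite{Den08}. It treats long range potentials in $\bbR^3$ with a short range radial derivative, and replaces the usual phase correction by an evolution equation on the sphere. Other results use randomness \cite{Bourgain,RoS} or, for the wave equation, oscillation of the potential \cite{Den19}. For potentials restricted only by membership in $L^p(\bbR^2)$, Cook's method reaches $p<2$, and the theory of Ionescu and Schlag \cite{IS}, which includes completeness, reaches $p=3/2$. To our knowledge, no existence theorem for wave operators, with any modifier, was available for $p=2$.

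In one dimension, Deift and Killip \cite{DK} proved that $L^2$ potentials preserve the absolutely continuous spectrum. Wave operators are a separate and harder matter. Christ and Kiselev \cite{CK} constructed them for $V\in L^p$ with $p<2$, and Denisov \cite{Den04a} for Dirac operators with $L^2$ potentials.

Simon \cite{Simon} conjectured that in $\bbR^d$ the condition $\int V^2(1+\abs x)^{1-d}dx<\infty$ preserves the absolutely continuous spectrum. Becker and Yang \cite{BY} have recently disproved this, in the plane in particular, by examples with pure point spectrum. Thus nothing like Theorem~\ref{thm.a1} holds under that weaker condition.

We make no claim about asymptotic completeness. Slowly decaying potentials can create additional channels of scattering even when the limits \eqref{a3} exist \cite{Ya79}.

\subsection{Main ideas of the proof}

Let $e^{-ik\omega\cdot x}\mu(x)$ be the distorted plane wave with direction $\omega\in\bbT$. When $\Im k>0$, the value of $\mu$ near the origin depends mainly on the potential in a parabolic neighbourhood of the ray $\bbR_+\omega$. At distance $r$ this neighbourhood has angular width $r^{-1/2}$, which accounts for the truncation in \eqref{a5}.

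Cut the plane into annuli of geometrically growing radii, and let $M_n(\omega)$ be the scale invariant size of $V$ in the part of the $n$th annulus near the ray. For most $\omega$ the sequence $M_n(\omega)$ is small in $\ell^2$, but not in $\ell^1$. We prove that the contributions linear in $M_n$ exponentiate, and that everything else is controlled by $\sum M_n^2$. An energy estimate, which uses that $V$ is real, makes this work for all $\Im k>0$, at the cost of a factor $\exp(C(\Im k)^{-N})$.

Cauchy's theorem then shows that $\Omega[V]$ is weakly close to the identity. Since $\Omega[V]$ is an isometry, it is strongly close. This step follows the classical proof of Szeg\H o asymptotics; Szeg\H o theory was applied to wave operators in \cite{Den04a}. The use of asymptotics at complex energies in several dimensions comes from \cite{Den04b}, and the flat triangular contour from \cite{Killip}.

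Finally, a general $V\in L^2$ differs from a small potential by an integrable one, and trace class scattering theory takes care of the latter. Discarding the integrable part changes the phase. We restore the phase by adding a term \eqref{a7}, whose cost in $L^2$ is arbitrarily small.

\subsection{Plan of the paper}

Section~\ref{sec.b} collects standard facts and a lemma on sequences. Section~\ref{sec.c} contains the energy estimate, and Section~\ref{sec.d} the asymptotics of $\mu$. Theorem~\ref{thm.a2} is proved in Section~\ref{sec.e}. Up to that point the argument is stationary. Time enters in Section~\ref{sec.f}, where we prove Theorem~\ref{thm.a1}.

\section{Preliminaries}\label{sec.b}

\subsection{Notation}

In Sections~\ref{sec.b}--\ref{sec.d} we fix $L\geq1$ and $r_0\geq1$, and set
$$
\Pi=\{k\in\bbC:\ 1/L\leq\Re k\leq L,\ 0<\Im k\leq1\},\qquad\gamma=10^{-3},\qquad\varkappa=\frac\gamma{32L^2}.
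$$
We take $k\in\Pi$ and write $\eta=\Im k$. The potential is real, has compact support and satisfies
\begin{equation}
\norm V_{L^\infty}\leq\varkappa,\qquad V(x)=0\ \text{ for }\abs x\leq r_0.
\label{b1}
\end{equation}
Constants $C$ and $c$ depend only on $L$ and $r_0$. The letter $\Lambda$ denotes a quantity $C\eta^{-N}$ with an absolute exponent $N$. All of them may change from line to line, and none depends on $V$ or on the direction $\omega$.

For $\omega\in\bbT$, let $\partial_\omega=\omega\cdot\nabla$ and
$$
\tau(x)=\abs x-\omega\cdot x,\qquad q(x)=\tau(x)/\abs x,\qquad\varrho(x)=e^{-\gamma\eta\tau(x)}.
$$
Thus $q=1-\cos\alpha\in[0,2]$, where $\alpha$ is the angle between $x$ and $\omega$, and
\begin{equation}
\nabla\tau=x/\abs x-\omega,\qquad\partial_\omega\tau=-q,\qquad\abs{\nabla\tau}^2=2q.
\label{b2}
\end{equation}
The function $\tau$ is non-negative and subadditive. Hence
\begin{equation}
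\varrho(x)\varrho(z)\leq\varrho(x+z),\qquad(1+\tau)\varrho\leq\Lambda.
\label{b3}
\end{equation}
Since $\int_{-\pi}^\pi e^{-s(1-\cos\alpha)}d\alpha\leq Cs^{-1/2}$, we also have
\begin{equation}
\int_{\abs x\leq R}\varrho\,dx\leq\Lambda R^{3/2},\qquad\int_{\abs x\leq R}\frac\varrho{\abs x}\,dx\leq\Lambda R^{1/2}.
\label{b4}
\end{equation}

\subsection{Two facts from scattering theory}

For $f\in C_0^\infty(\bbR^2)$ and $k$ in the open first quadrant, put
\begin{equation}
a(k,\omega)=\int e^{-ik\omega\cdot x}\bigl(f-V(H-k^2)^{-1}f\bigr)(x)\,dx.
\label{b5}
\end{equation}

\begin{proposition}\label{prp.b1}
\begin{enumerate}[\rm (i)]
\item
Let $V$ be real, bounded and compactly supported. Then $W_+=W_+(H,H_0)$ exists. The function $a(k,\omega)$ is analytic in $k$ and extends continuously to $k>0$, where $a(k,\omega)=2\pi\,\wh{W_+^*f}(k\omega)$.
\item
Let $H$ and $\wt H$ be self-adjoint operators such that $(H-i)^{-1}-(\wt H-i)^{-1}$ is of trace class. Then $e^{itH}e^{-it\wt H}g$ converges as $t\to+\infty$ for every $g$ in the absolutely continuous subspace of $\wt H$.
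\end{enumerate}
\end{proposition}

Part (i) combines the limiting absorption principle with the stationary formula for $W_+$; see \cite{Agmon} or \cite[Chapter~6]{Ya10}. Part (ii) is the Kuroda--Birman theorem \cite[Theorem~XI.9]{RS3}.

\subsection{Distorted plane waves}

Let $u_0(x)=e^{-ik\omega\cdot x}$ and define $\mu\in H^2_{\rm loc}(\bbR^2)$ by
$$
u_0\mu=u_0-(H-k^2)^{-1}(Vu_0).
$$
As $V$ is real, the resolvent coincides with its transpose. So \eqref{b5} becomes
\begin{equation}
a(k,\omega)=\int e^{-ik\omega\cdot x}f(x)\mu(x)\,dx.
\label{b6}
\end{equation}
The function $\mu$ satisfies
\begin{gather}
-\Delta\mu+2ik\,\partial_\omega\mu+V\mu=0,
\label{b7}\\
\mu(x)=1-\int G(y-x)V(y)\mu(y)\,dy,
\label{b8}
\end{gather}
where
$$
G(z)=e^{ik\tau(z)}g(\abs z),\qquad g(r)=\tfrac i4e^{-ikr}H_0^{(1)}(kr),
$$
and $H_0^{(1)}$ is the Hankel function. Its standard asymptotics at zero and at infinity give, for all $r>0$,
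\begin{equation}
\abs{g(r)}\leq Cr^{-1/2},\qquad\abs{g'(r)}\leq Cr^{-3/2},\qquad\abs{G(z)}\leq C\abs z^{-1/2}\varrho(z)^5.
\label{b9}
\end{equation}
By \eqref{b8}, $\mu$ is bounded for each fixed $V$. We denote the first Born term at the origin by
$$
\lambda=\lambda(k,\omega)=\int G(y)V(y)\,dy.
$$

\subsection{A lemma on sequences}

The next lemma is a quantitative variant of the discrete Hartman--Wintner theorem; compare \cite{BL}. It is important that the perturbation need not be small.

\begin{lemma}\label{lma.b2}
Let $c_n\in\bbC$ and $E_n\geq0$ for $n\geq0$, with $c_n\to1$ and $E_n\to0$. Let $(\lambda_n)_{n\geq1}$ be a finitely supported complex sequence. Suppose that for $n\geq1$
\begin{equation}
\begin{gathered}
\abs{\lambda_n}\leq\delta_n,\qquad\abs{c_{n-1}-(1-\lambda_n)c_n}\leq\delta_nE_n,\\
E_{n-1}\leq\delta_n\abs{c_n}+(\tfrac14+\delta_n)E_n,
\end{gathered}
\label{b10}
\end{equation}
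where $\delta=(\sum\delta_n^2)^{1/2}<\infty$. Then, with $\lambda=\sum\lambda_n$ and an absolute constant $C$,
$$
\abs{e^\lambda c_0-1}+\abs{e^\lambda}E_0\leq C\delta e^{C\delta^2}.
$$
\end{lemma}

\begin{proof}
Put $x_n=c_n\exp(\sum_{j>n}\lambda_j)$ and $y_n=E_n\abs{\exp(\sum_{j>n}\lambda_j)}$. Using $\abs{e^z(1-z)-1}\leq\abs z^2e^{\abs z}$, we obtain
\begin{equation}
\begin{aligned}
\abs{x_{n-1}-x_n}&\leq e^{\delta_n}\bigl(\delta_n^2\abs{x_n}+\delta_ny_n\bigr),\\
y_{n-1}&\leq e^{\delta_n}\bigl(\delta_n\abs{x_n}+(\tfrac14+\delta_n)y_n\bigr).
\end{aligned}
\label{b11}
\end{equation}
We claim that $Q_n=\abs{x_n}^2+y_n^2$ satisfies $Q_{n-1}\leq e^{C\delta_n^2}Q_n$. If $\delta_n\geq1/10$, this follows from $Q_{n-1}\leq C(1+\delta_n)^4e^{2\delta_n}Q_n$. If $\delta_n<1/10$, then
\begin{equation}
\abs{x_{n-1}}\leq(1+2\delta_n^2)\abs{x_n}+2\delta_ny_n,\qquad y_{n-1}\leq2\delta_n\abs{x_n}+\tfrac12y_n.
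\label{b12}
\end{equation}
Squaring, we get
$$
\abs{x_{n-1}}^2\leq(1+C\delta_n^2)\abs{x_n}^2+\tfrac12y_n^2,\qquad y_{n-1}^2\leq8\delta_n^2\abs{x_n}^2+\tfrac12y_n^2,
$$
and the claim follows by addition.

Since $Q_n\to1$, we have $Q_n\leq e^{C\delta^2}$ for all $n$. This proves the lemma for $\delta\geq1/10$. If $\delta<1/10$, then $\abs{x_n}\leq C$, and iteration of the second inequality in \eqref{b12} gives $\sum y_n^2\leq C\delta^2$. Summing the first inequality in \eqref{b11}, we find $\abs{x_0-1}\leq C\delta^2$.
\end{proof}

\section{An energy estimate}\label{sec.c}

Here we show that, for most directions $\omega$, a weighted norm of $\mu$ on a disc is controlled by a weaker norm on a larger annulus. We first need a form bound for $V$ on circles.

Let $\bbT_r=\{\abs x=r\}$, equipped with arc length; a prime denotes the derivative along $\bbT_r$. Define $\beta(r,\omega)$ as the least number $\beta\geq0$ such that
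\begin{equation}
\int_{\bbT_r}\abs V\abs w^2\leq\int_{\bbT_r}\Bigl(\varkappa\abs{w'}^2+\Bigl(\varkappa q+\frac\varkappa{1+r}+\beta\Bigr)\abs w^2\Bigr)\quad\text{for all }w\in H^1(\bbT_r).
\label{c1}
\end{equation}
It suffices to test \eqref{c1} on a countable set of trigonometric polynomials, so $\beta$ is measurable. By \eqref{b1}, we have $\beta\leq\varkappa$, and $\beta=0$ for $r<1$.

\begin{lemma}\label{lma.c1}
We have $\int_\bbT\int_0^\infty\beta(r,\omega)\,dr\,d\omega\leq C\norm V_{L^2}^2$.
\end{lemma}

\begin{proof}
We use a covering of the kind familiar from proofs of Lieb--Thirring inequalities; see e.g.\ \cite{Weidl}. Fix $r\geq1$ and let $\vartheta=\varkappa/8$. On an arc $I\subset\bbT_r$ of length $\ell$,
$$
\sup_I\abs w^2\leq2\ell\int_I\abs{w'}^2+2\ell^{-1}\int_I\abs w^2.
$$
If $\ell^3\int_IV^2\leq\vartheta^2$, then $\int_I\abs V\leq\vartheta/\ell$, and therefore
\begin{equation}
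\int_I\abs V\abs w^2\leq2\vartheta\int_I\bigl(\abs{w'}^2+\ell^{-2}\abs w^2\bigr).
\label{c2}
\end{equation}
If this applies to the whole circle, then $\beta(r,\cdot)=0$.

Otherwise, every point is the initial point of an arc with $\ell^3\int_IV^2=\vartheta^2$ and $\ell<2\pi r$. The lengths of these arcs are bounded below. Laying them end to end, we cover $\bbT_r$ by finitely many arcs $I_j$, of lengths $\ell_j$, with multiplicity at most two almost everywhere. By \eqref{c2},
$$
\int_{\bbT_r}\abs V\abs w^2\leq\frac\varkappa2\int_{\bbT_r}\Bigl(\abs{w'}^2+\max_j\bigl(\ell_j^{-2}\1_{I_j}\bigr)\abs w^2\Bigr).
$$
If $\ell_j^2\geq r$, then $\ell_j^{-2}\leq2/(1+r)$. If $\ell_j^2<r$, let $\Theta_j$ be the set of $\omega$ for which $q<\ell_j^{-2}$ somewhere on $I_j$. Its measure is at most $\ell_j/r+C/\ell_j\leq C/\ell_j$. Thus
$$
\beta(r,\omega)\leq\sum_{\ell_j^2<r}\ell_j^{-2}\1_{\Theta_j}(\omega),\qquad\int_\bbT\beta(r,\omega)\,d\omega\leq C\sum_j\ell_j^{-3}\leq C\int_{\bbT_r}V^2.
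$$
It remains to integrate over $r$.
\end{proof}

The following weighted estimate is of Combes--Thomas type \cite{CT}. Note the different powers of $\varrho$ on the two sides.

\begin{lemma}\label{lma.c2}
Suppose that
\begin{equation}
\int_0^\infty\beta(r,\omega)\,dr\leq1.
\label{c3}
\end{equation}
Then for all $k\in\Pi$ and $R\geq1$,
$$
\norm{\varrho\mu}_{L^2(\abs x\leq R)}\leq C\eta^{-1}\norm{\varrho^4\mu}_{L^2(16R\leq\abs x\leq32R)}.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: an inequality for a general weight.}
Let $p$ be a real Lipschitz function with compact support, and let $w=p\mu$. Then
$$
\nabla\mu\cdot\nabla(p^2\overline\mu)=\abs{\nabla w}^2-\abs{\nabla p}^2\abs\mu^2+2i\Im(\overline\mu\,\nabla p\cdot\nabla w).
$$
Multiply \eqref{b7} by $(i\overline k/\eta)p^2\overline\mu$, integrate and take the real part. Since $i\overline k/\eta=1+i\Re k/\eta$, this gives
$$
\int\Bigl(\abs{\nabla w}^2+V\abs w^2-\abs{\nabla p}^2\abs\mu^2-\frac{2\Re k}\eta\Im(\overline\mu\,\nabla p\cdot\nabla w)+\frac{2\abs k^2}\eta p\,\partial_\omega p\,\abs\mu^2\Bigr)=0.
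$$
The modulus of the fourth term is at most $\frac12\abs{\nabla w}^2+2(\Re k)^2\eta^{-2}\abs{\nabla p}^2\abs\mu^2$. Hence
$$
\int\Bigl(\tfrac12\abs{\nabla w}^2+V\abs w^2+\frac{2\abs k^2}{\eta^2}\bigl(\eta\,p\,\partial_\omega p-\abs{\nabla p}^2\bigr)\abs\mu^2\Bigr)\leq0.
$$
We take $p=\chi e^{\eta h}$ with a real Lipschitz function $h$. Here $0\leq\chi\leq1$, $\abs{\nabla\chi}\leq1/R$, $\chi=1$ for $\abs x\leq16R$ and $\chi=0$ for $\abs x\geq32R$. We obtain
\begin{multline}
\int\Bigl(\tfrac12\abs{\nabla w}^2+\bigl(V+2\abs k^2(\partial_\omega h-2\abs{\nabla h}^2)\bigr)\abs w^2\Bigr)\\
\leq\frac C{\eta^2R}\int_{16R\leq\abs x\leq32R}e^{2\eta h}\abs\mu^2.
\label{c4}
\end{multline}

\emph{Step 2: the choice of $h$.}
Let $h(x)=-\gamma_R(\abs x)\tau(x)+b(\abs x)$, where
$$
\gamma_R(r)=\gamma\min\bigl\{4,\max\{1,\sqrt{r/R}\}\bigr\},\qquad b(r)=L^2\int_0^r\Bigl(\frac{2\varkappa}{1+s}+\beta(s,\omega)\Bigr)ds.
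$$
Then $\gamma\leq\gamma_R\leq1/144$, $0\leq\gamma_R'\leq\gamma_R/(2r)$ and $0\leq b'\leq\gamma/8$. By \eqref{b2} and $\partial_\omega\abs x=1-q$,
\begin{gather*}
\partial_\omega h\geq\tfrac12\gamma_Rq+b'(1-q),\\
\abs{\nabla h}^2\leq\bigl(\gamma_R\sqrt{2q}+\tfrac12\gamma_Rq+b'\bigr)^2\leq9\gamma_R^2q+2(b')^2.
\end{gather*}
It follows that
$$
\partial_\omega h-2\abs{\nabla h}^2\geq\bigl(\tfrac12\gamma_R-18\gamma_R^2-b'\bigr)q+b'(1-4b')\geq\tfrac14\gamma q+\tfrac12b'.
$$
As $\abs k\geq1/L$, we arrive at
\begin{equation}
2\abs k^2(\partial_\omega h-2\abs{\nabla h}^2)\geq\varkappa q+\frac{2\varkappa}{1+\abs x}+\beta(\abs x,\omega).
\label{c5}
\end{equation}

\emph{Step 3: conclusion.}
Integrate \eqref{c1} over $r$ and use \eqref{c5}. This shows that the left side of \eqref{c4} is at least $\varkappa\int\abs w^2(1+\abs x)^{-1}dx$. By \eqref{c3},
$$
(1+r)^\nu\leq e^{2\eta b(r)}\leq C(1+r)^\nu,\qquad\nu=4\eta L^2\varkappa<1.
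$$
So the left side of \eqref{c4} is at least $cR^{\nu-1}\int_{\abs x\leq R}\varrho^2\abs\mu^2$. The right side is at most $C\eta^{-2}R^{\nu-1}\int_{16R\leq\abs x\leq32R}\varrho^8\abs\mu^2$.
\end{proof}

\section{Asymptotics at complex energies}\label{sec.d}

\subsection{Exponentiation of the first Born term}

Let $r_n=32^nr_0$ and $B_n=\{\abs x\leq r_n\}$. Put $A_0=B_0$ and $A_n=B_n\setminus B_{n-1}$ for $n\geq1$. Define
$$
M_n(\omega)^2=r_n^{1/2}\int_{A_n}\frac{V(x)^2}{1+\tau(x)}\,dx,\qquad J(\omega)^2=\sum_{n\geq1}M_n(\omega)^2;
$$
note that $M_0=0$. Since $\int_\bbT(1+\tau(x))^{-1}d\omega=2\pi(1+2\abs x)^{-1/2}$, we have
\begin{equation}
\int_\bbT J(\omega)^2d\omega\leq C\norm V_{L^2}^2.
\label{d1}
\end{equation}
Also, by \eqref{b3},
\begin{equation}
\norm{\varrho V}_{L^2(A_n)}\leq\Lambda r_n^{-1/4}M_n.
\label{d2}
\end{equation}

The oscillation of $\mu$ on $A_n$ is governed by the kernel
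$$
K_n(x,y)=G(y-x)-\1_{\{\abs y>r_n\}}G(y).
$$

\begin{lemma}\label{lma.d1}
For $n\geq0$, $j\geq1$ and $y\in A_j$,
$$
r_n^{-3/4}\norm{\varrho^4K_n(\cdot,y)}_{L^2(A_n)}\leq\Lambda\varrho(y)^2\times
\begin{cases}
r_n^{1/2}r_j^{-1},&j\geq n-1,\\
r_n^{-2},&j\leq n-2.
\end{cases}
$$
\end{lemma}

\begin{proof}
Let $x\in A_n$.

\emph{Case $\abs{j-n}\leq1$.} By \eqref{b3} and \eqref{b9},
\begin{align*}
\varrho(x)^4\abs{G(y-x)}&\leq C\varrho(y)^4\varrho(y-x)\abs{y-x}^{-1/2},\\
\varrho(x)^4\abs{G(y)}&\leq Cr_n^{-1/2}\varrho(y)^4\varrho(x).
\end{align*}
By \eqref{b4}, the $L^2(A_n)$ norm of each right side is at most $\Lambda r_n^{1/4}\varrho(y)^4$.

\emph{Case $j\geq n+2$.} Here $\abs x\leq\abs y/32$. Let $z=y-sx$ with $0\leq s\leq1$, so that $\abs z$ is comparable to $r_j$. Write $x=\abs x\omega+\abs x\nabla\tau(x)$. Then \eqref{b2} gives
$$
\abs{x\cdot\nabla\tau(z)}\leq\abs xq(z)+2\abs x\sqrt{q(x)q(z)}\leq2(\abs x/\abs z)^{1/2}(\tau(x)+\tau(z)).
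$$
Together with the bounds for $g$ and $g'$ in \eqref{b9}, this yields
$$
\abs{x\cdot\nabla G(z)}\leq Cr_n^{1/2}r_j^{-1}(1+\tau(x)+\tau(z))\varrho(z)^5.
$$
Now use \eqref{b3} and $\varrho(x)\varrho(z)\leq\varrho(sx)\varrho(z)\leq\varrho(y)$, and integrate over $s$. We get
$$
\varrho(x)^4\abs{K_n(x,y)}\leq\Lambda r_n^{1/2}r_j^{-1}\varrho(y)^2\varrho(x),
$$
and \eqref{b4} finishes this case.

\emph{Case $j\leq n-2$.} Now $\abs{y-x}\geq\abs y\geq1$. Therefore
$$
\tau(x)+\tau(y-x)=\abs x+\abs{y-x}-\omega\cdot y\geq\abs x+\tau(y),
$$
and so $\varrho(x)^4\abs{G(y-x)}\leq Ce^{-4\gamma\eta\abs x}\varrho(y)^4\leq\Lambda r_n^{-3}\varrho(y)^2$. The area of $A_n$ is at most $\pi r_n^2$, which gives the claim.
\end{proof}

\begin{lemma}\label{lma.d2}
If $\omega$ satisfies \eqref{c3}, then for all $k\in\Pi$,
$$
\norm{e^\lambda\mu-1}_{L^2(B_0)}\leq\Lambda J(\omega)\exp\bigl(\Lambda J(\omega)^2\bigr).
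$$
\end{lemma}

\begin{proof}
We shall apply Lemma~\ref{lma.b2}. Define
\begin{gather*}
c_n=1-\int_{\abs y>r_n}GV\mu,\qquad\lambda_n=\int_{A_n}GV,\\
N_n=r_n^{-3/4}\norm{\varrho\mu}_{L^2(B_n)},\qquad e_n=r_n^{-3/4}\norm{\varrho^4(\mu-c_n)}_{L^2(A_n)},\\
M_n^*=\sum_{j\leq n}2^{j-n}M_j,\qquad E_n=\sum_{j\geq n}4^{n-j}M_j^*N_j.
\end{gather*}
Then $\sum\lambda_n=\lambda$, $M_n\leq M_n^*$, $M_{n-1}^*\leq2M_n^*$ and $\sum(M_n^*)^2\leq4J^2$. Since $V$ has compact support, $c_n=1$ and $\lambda_n=0$ for large $n$. Since $\mu$ is bounded, so is the sequence $N_n$. Hence $E_n$ is finite and tends to zero.

\emph{Step 1: the oscillation $e_n$.}
By \eqref{b8},
$$
\mu(x)-c_n=-\sum_{j\geq1}\int_{A_j}K_n(x,y)V(y)\mu(y)\,dy.
$$
By \eqref{d2} and the Cauchy--Schwarz inequality,
$$
\int_{A_j}\varrho^2\abs{V\mu}\leq\Lambda r_j^{-1/4}r_l^{3/4}M_jN_l,\qquad l=\max\{j,n\}.
$$
We combine these with Lemma~\ref{lma.d1} and Minkowski's inequality. For $j\geq n$ we have $(r_n/r_j)^{1/2}\leq4^{n-j}$, and for $j<n$ we have $r_n^{-1}\leq2^{j-n}$. Thus
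\begin{equation}
e_n\leq\Lambda N_n\sum_{j\leq n}2^{j-n}M_j+\Lambda\sum_{j>n}4^{n-j}M_jN_j\leq\Lambda E_n.
\label{d3}
\end{equation}

\emph{Step 2: the recursion for $c_n$.}
Let $n\geq1$. By definition,
$$
c_{n-1}-(1-\lambda_n)c_n=-\int_{A_n}GV(\mu-c_n).
$$
On $A_n$ we have $\abs G\leq Cr_n^{-1/2}\varrho^5$. So \eqref{b4}, \eqref{d2} and \eqref{d3} give
\begin{equation}
\abs{\lambda_n}\leq\Lambda M_n,\qquad\abs{c_{n-1}-(1-\lambda_n)c_n}\leq\Lambda M_ne_n\leq\Lambda M_nE_n.
\label{d4}
\end{equation}

\emph{Step 3: the recursion for $E_n$.}
Lemma~\ref{lma.c2} with $R=r_{n-1}$, followed by \eqref{b4} and \eqref{d3}, yields
$$
N_{n-1}\leq\Lambda r_n^{-3/4}\norm{\varrho^4\mu}_{L^2(A_n)}\leq\Lambda(\abs{c_n}+E_n).
$$
Consequently,
\begin{equation}
E_{n-1}=M_{n-1}^*N_{n-1}+\tfrac14E_n\leq\Lambda M_n^*(\abs{c_n}+E_n)+\tfrac14E_n.
\label{d5}
\end{equation}

By \eqref{d4} and \eqref{d5}, the conditions \eqref{b10} hold with $\delta_n=\Lambda M_n^*$. As $\varrho\geq c$ on $B_0$, we also have
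$$
\norm{e^\lambda\mu-1}_{L^2(B_0)}\leq C\abs{e^\lambda c_0-1}+C\abs{e^\lambda}e_0.
$$
The claim now follows from \eqref{d3} and Lemma~\ref{lma.b2}.
\end{proof}

\subsection{Comparison of the Born term with the phase}

Neither $\lambda$ nor $\Phi_\infty$ can be bounded in terms of $\norm V_{L^2}$. The next lemma shows that their difference
$$
\sigma(k,\omega)=\lambda(k,\omega)-\frac{i\Phi_\infty(\omega)}{2k}
$$
can.

\begin{lemma}\label{lma.d3}
For $k\in\Pi$ we have $\norm{\sigma(k,\cdot)}_{L^2(\bbT)}\leq\Lambda\norm V_{L^2}$.
\end{lemma}

\begin{proof}
The $m$th Fourier coefficient of $\sigma(k,\cdot)$ equals
$$
\int_1^\infty V_m(r)\Bigl(\Gamma_m(r)-\frac i{2k}\1_{\{m^2\leq r\}}\Bigr)dr,
$$
where
$$
\Gamma_m(r)=rg(r)\int_{-\pi}^\pi e^{ikr(1-\cos\alpha)}e^{im\alpha}\,d\alpha.
$$
Let $r\geq1$. Observe that $\int_{-\pi}^\pi\abs\alpha e^{-\eta r(1-\cos\alpha)}d\alpha\leq\Lambda/r$. Using $\abs{e^{im\alpha}-1}\leq\abs{m\alpha}$ for the first bound below, and one integration by parts for the second, we find
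$$
\abs{\Gamma_m(r)-\Gamma_0(r)}\leq\Lambda\abs mr^{-1/2},\qquad\abs{\Gamma_m(r)}\leq\Lambda r^{1/2}/\abs m\quad(m\neq0).
$$
Further, the integral defining $\Gamma_0$ is a Bessel function, and the asymptotics of the Hankel functions give
$$
\Gamma_0(r)=\frac{i\pi r}4H_0^{(1)}(kr)\bigl(H_0^{(1)}(kr)+H_0^{(2)}(kr)\bigr)=\frac i{2k}+O(r^{-1})+O(e^{-2\eta r}).
$$
In particular, $\abs{\Gamma_0(r)-i/(2k)}\leq\Lambda/r$. Splitting the integral at $r=m^2$, we conclude that
$$
\sup_m\int_1^\infty\Bigl|\Gamma_m(r)-\frac i{2k}\1_{\{m^2\leq r\}}\Bigr|^2\frac{dr}r\leq\Lambda.
$$
The lemma follows from the Cauchy--Schwarz inequality and the identity $\norm V_{L^2}^2=2\pi\sum_m\int\abs{V_m(r)}^2r\,dr$.
\end{proof}

\section{Return to real energies}\label{sec.e}

\begin{proof}[Proof of Theorem~\ref{thm.a2}]
Let $f\in C_0^\infty(\bbR^2)$ and $0<k_1<k_2$. Choose $r_0$ and $L$ so that $\supp f\subset B_0$ and $[k_1,k_2]\subset(1/L,L)$. Let $V\in\calV(\rho)$ have compact support, with $\rho$ so large that \eqref{b1} holds. In this proof constants may also depend on $f$, $k_1$, $k_2$ and the test functions chosen below, but not on $V$ or $\rho$. Put
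$$
F(k,\omega)=e^{i\Phi_\infty(\omega)/(2k)}a(k,\omega)-\int e^{-ik\omega\cdot x}f(x)\,dx.
$$
By Proposition~\ref{prp.b1}(i), $F$ is analytic in $k$ and continuous up to the positive half-line. For $k>0$, the value $F(k,\omega)/(2\pi)$ is the Fourier transform of $\Omega[V]^*f-f$ at the point $k\omega$.

\emph{Step 1: good directions.}
By Lemma~\ref{lma.d3}, there is an absolute exponent $N_0$ such that the area integral
$$
\Sigma(\omega)^2=\int_\Pi\abs{\sigma(k,\omega)}^2(\Im k)^{N_0}\,d^2k
$$
satisfies $\int_\bbT\Sigma^2d\omega\leq C\rho^{-2}$. Suppose that
\begin{equation}
k_1\leq\Re k\leq k_2,\qquad0<\eta\leq1/2.
\label{e1}
\end{equation}
Then a disc of radius $c\eta$ about $k$ lies in $\Pi$. As $\sigma$ is analytic in $k$, the mean value inequality gives $\abs{\sigma(k,\omega)}\leq\Lambda\Sigma(\omega)$.

Call $\omega$ \emph{good} if \eqref{c3} holds and $J(\omega)^2+\Sigma(\omega)^2\leq1/\rho$. By Lemma~\ref{lma.c1}, \eqref{d1} and Chebyshev's inequality, the remaining directions form a set of measure at most $C/\rho$. By \eqref{b6},
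$$
F(k,\omega)=\int e^{-ik\omega\cdot x}f(x)\bigl(e^{-\sigma}(e^\lambda\mu(x)-1)+(e^{-\sigma}-1)\bigr)dx.
$$
So Lemma~\ref{lma.d2} shows that for good $\omega$ and $k$ as in \eqref{e1},
\begin{equation}
\abs{F(k,\omega)}\leq\rho^{-1/2}\exp(C\eta^{-N}).
\label{e2}
\end{equation}
Here $N$ is an absolute positive integer, which we now fix.

\emph{Step 2: deformation of the contour.}
Let $T$ be the closed isosceles triangle in the upper half-plane with base $[k_1,k_2]$, height at most $1/2$ and base angles at most $\pi/(3N+3)$. For a polynomial $P$, set
$$
\varphi(k)=P(k)\exp\bigl(-[(k-k_1)(k_2-k)]^{-N-1}\bigr).
$$
On $T\setminus\{k_1,k_2\}$ the argument of $[(k-k_1)(k_2-k)]^{-N-1}$ lies in $[-\pi/3,\pi/3]$. Hence $\varphi$ extends continuously to $T$, and $\abs{\varphi(k)}\leq C\exp(-c\eta^{-N-1})$ on the two upper sides. By Cauchy's theorem and \eqref{e2},
\begin{equation}
\Bigl|\int_{k_1}^{k_2}F(k,\omega)\varphi(k)\,dk\Bigr|\leq C\rho^{-1/2}\quad\text{for good }\omega.
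\label{e3}
\end{equation}

\emph{Step 3: weak and strong convergence.}
Let $Y\in C(\bbT)$ and define $\psi$ by
\begin{equation}
\overline{\wh\psi(k\omega)}=k^{-1}\varphi(k)\1_{[k_1,k_2]}(k)Y(\omega).
\label{e4}
\end{equation}
Then
$$
(\Omega[V]^*f-f,\psi)=\frac1{2\pi}\int_\bbT Y(\omega)\int_{k_1}^{k_2}F(k,\omega)\varphi(k)\,dk\,d\omega.
$$
By \eqref{e3}, the good directions contribute $O(\rho^{-1/2})$. So do the others, by the Cauchy--Schwarz inequality, since $\norm{\Omega[V]^*f-f}\leq2\norm f$ and their measure is at most $C/\rho$.

The functions $f$ are dense in $L^2(\bbR^2)$, and so is the linear span of the functions \eqref{e4}. Therefore $\Omega[V^{(j)}]\to I$ weakly for any sequence of compactly supported $V^{(j)}\in\calV(\rho_j)$ with $\rho_j\to\infty$. These operators are isometries, so for every $\psi\in L^2(\bbR^2)$,
$$
\norm{\Omega[V^{(j)}]\psi-\psi}^2=2\norm\psi^2-2\Re(\Omega[V^{(j)}]\psi,\psi)\to0.
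$$
This is equivalent to the assertion of the theorem.
\end{proof}

\section{Putting the pieces together}\label{sec.f}

Let $\calD$ be the dense set of $\psi$ with $\wh\psi\in C_0^\infty(\bbR^2\setminus\{0\})$. For $t\geq1$ write
$$
U(t)=e^{-itH_0}Z_t,\qquad Z_t=\exp\Bigl(-i\,\frac{\Phi_t(D/\abs D)}{2\abs D}\Bigr).
$$
In this section constants may depend on $\psi$ and $V$.

For any real $V\in L^2(\bbR^2)$ and $1\leq t\leq R$, the definition \eqref{a5} and the Cauchy--Schwarz inequality give
\begin{align*}
\norm{\Phi_R-\Phi_t}_{L^2(\bbT)}&\leq(\log(R/t))^{1/2}\norm V_{L^2(\abs x>t)},\\
\norm{\Phi_R'-\Phi_t'}_{L^2(\bbT)}&\leq R^{1/2}\norm V_{L^2(\abs x>t)}.
\end{align*}
In particular, $\norm{\Phi_R}_{H^1(\bbT)}=o(R^{1/2})$. Hence for $\psi\in\calD$ and any fixed $K\geq1$,
\begin{equation}
\sup_{t\leq R\leq Kt}\norm{(Z_R-Z_t)\psi}\to0,\qquad\norm{\abs xZ_t\psi}=o(t^{1/2})\qquad(t\to\infty).
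\label{f1}
\end{equation}

We first convert Theorem~\ref{thm.a2} into a statement about the dynamics.

\begin{lemma}\label{lma.f1}
Let $\psi\in\calD$ and $\eps>0$, and let $\rho$ be given by Theorem~\ref{thm.a2}. Then for every $V\in\calV(\rho)$, not necessarily of compact support:
\begin{enumerate}[\rm (i)]
\item
$\limsup_{t\to+\infty}\norm{U(t)\psi-e^{-itH}\psi}\leq\eps$;
\item
there is a vector $g$ in the absolutely continuous subspace of $H$ with $\norm{g-\psi}\leq\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V^R=V\1_{\{\abs x\leq R\}}$, $H^R=H_0+V^R$ and $W^R=W_+(H^R,H_0)$. Then $V^R\in\calV(\rho)$ and $\Omega[V^R]=W^RZ_R$. Thus
\begin{equation}
\norm{W^RZ_R\psi-\psi}\leq\eps\quad\text{for all }R\geq1.
\label{f2}
\end{equation}

(i) We take $R=Kt$, with $K\geq1$ fixed for the moment.

\emph{Step 1: Cook's estimate after time $t$.}
Choose a Schwartz function $\chi$ with $\chi(0)=1$ and $\wh\chi\in C_0^\infty$, and put $\psi_t=\chi(x/\sqrt t)Z_t\psi$. By \eqref{f1}, $\norm{\psi_t-Z_t\psi}\to0$. Let $v>0$ be such that $\abs\xi\geq2v$ on $\supp\wh\psi$. We claim that for large $t$ and all $s\geq t$,
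\begin{equation}
\abs{(e^{-isH_0}\psi_t)(x)}\leq
\begin{cases}
Cs^{-1},&x\in\bbR^2,\\
Cs^{-2},&\abs x\leq vs.
\end{cases}
\label{f3}
\end{equation}
For the first bound we use the formula
\begin{equation}
(e^{-isH_0}u)(x)=\frac{e^{i\abs x^2/(4s)}}{2is}\,\wh{u^{(s)}}\Bigl(\frac x{2s}\Bigr),\qquad u^{(s)}(y)=e^{i\abs y^2/(4s)}u(y).
\label{f4}
\end{equation}
The Fourier transforms of the functions $e^{i\abs y^2/(4s)}\chi(y/\sqrt t)$, $s\geq t$, are bounded in $L^1$, and $\abs{\wh{Z_t\psi}}=\abs{\wh\psi}$ is bounded. This gives the first bound.

For the second, note that for large $t$ the function $\wh{\psi_t}$ is supported in a fixed compact subset of $\{\abs\xi\geq v\}$. Its derivatives of order $l$ are $O(t^{l/2})$. If $\abs x\leq vs$, then the gradient of $\xi\mapsto x\cdot\xi-s\abs\xi^2$ has modulus at least $vs$ on this set. Four integrations by parts give the bound $Ct^2s^{-4}\leq Cs^{-2}$.

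By \eqref{f3},
\begin{align*}
\norm{W^R\psi_t-e^{itH^R}e^{-itH_0}\psi_t}&\leq\int_t^\infty\norm{V^Re^{-isH_0}\psi_t}\,ds\\
&\leq Ct^{-1}+C\log(1+K/v)\norm V_{L^2(\abs x\geq vt)}.
\end{align*}
The right side tends to zero. In view of \eqref{f1} and \eqref{f2}, we obtain
\begin{equation}
\limsup_{t\to\infty}\norm{U(t)\psi-e^{-itH^R}\psi}\leq\eps.
\label{f5}
\end{equation}

\emph{Step 2: removal of the cut-off.}
Let $\zeta\in C_0^\infty(\{\abs x<1\})$ with $\zeta(0)=1$, and let $\zeta_R(x)=\zeta(x/R)$. The orbit $e^{-isH}\psi$ is bounded in $H^1(\bbR^2)$, so $\norm{[H_0,\zeta_R]e^{-isH}\psi}\leq C/R$. Since $V=V^R$ on $\supp\zeta_R$, Duhamel's formula gives
$$
\norm{\zeta_Re^{-itH}\psi-e^{-itH^\#}\zeta_R\psi}\leq Ct/R
$$
both for $H^\#=H$ and for $H^\#=H^R$. Therefore
$$
\norm{e^{-itH}\psi-e^{-itH^R}\psi}\leq C/K+2\norm{(1-\zeta_R)\psi},
$$
with $C$ independent of $K$. Combine this with \eqref{f5}, and let first $t\to\infty$ and then $K\to\infty$.

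(ii) Let $g$ be a weak limit of $g_R=W^RZ_R\psi$ along a sequence $R\to\infty$. By \eqref{f2}, $\norm{g-\psi}\leq\eps$. The operators $H^R$ converge to $H$ in the strong resolvent sense. So for every bounded continuous real function $\phi$, we have $\phi(H^R)g_R\to\phi(H)g$ weakly. By the intertwining property, $\norm{\phi(H^R)g_R}=\norm{\phi(H_0)\psi}$. Hence $\norm{\phi(H)g}\leq\norm{\phi(H_0)\psi}$. Thus the spectral measure of $g$ for $H$ is dominated by that of $\psi$ for $H_0$, which is absolutely continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.a1}]
Complex conjugation turns $e^{itH}U(t)$ into $e^{-itH}U(-t)$, so we only consider $t\to+\infty$. It suffices to prove convergence on $\calD$. Fix $\psi\in\calD$ and $\eps>0$, and take $\rho$ from Theorem~\ref{thm.a2}.

\emph{Step 1: a small potential with almost the same phase.}
Let $V^\flat$ be the restriction of $V$ to the set where $\abs x>R_0$ and $\abs{V(x)}\leq1/(2\rho)$. For large $R_0$ we have $V^\flat\in\calV(2\rho)$. The remainder $V^\sharp=V-V^\flat$ vanishes outside a set of finite measure, and so $V^\sharp\in L^1\cap L^2$. The sum in \eqref{a5} has at most $3r$ terms, whence
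$$
\norm{\Phi_R[V^\sharp]-\Phi_t[V^\sharp]}_{L^\infty(\bbT)}\leq\norm{V^\sharp}_{L^1(\abs x>t)},\qquad1\leq t\leq R.
$$
Put $P=\Phi_{R_1}[V^\sharp]$, where $R_1$ will be chosen presently. This is a real trigonometric polynomial of degree at most $\sqrt{R_1}$. By \eqref{a7} and \eqref{a8}, we have $V_{P,S}\in\calV(2\rho)$ for sufficiently large $S\geq R_1$. Moreover, $\Phi_t[V_{P,S}]=P$ for $t\geq S^2$. Set
$$
\wt V=V^\flat+V_{P,S}\in\calV(\rho),\qquad\wt H=H_0+\wt V,
$$
and let $\wt U(t)$ be the evolution \eqref{a6} built from $\wt V$. For $t\geq S^2$,
$$
\norm{\Phi_t[V]-\Phi_t[\wt V]}_{L^\infty(\bbT)}=\norm{\Phi_t[V^\sharp]-P}_{L^\infty(\bbT)}\leq\norm{V^\sharp}_{L^1(\abs x>R_1)}.
$$
Since $\wh\psi$ vanishes near the origin, we can choose $R_1$ so that
\begin{equation}
\norm{U(t)\psi-\wt U(t)\psi}\leq\eps,\qquad t\geq S^2.
\label{f6}
\end{equation}

\emph{Step 2: convergence.}
The difference $Q=V-\wt V$ is integrable, so $\abs Q^{1/2}(H_0+1)^{-1}$ is Hilbert--Schmidt. Both $H$ and $\wt H$ have the same domain as $H_0$. It follows that
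$$
(H-i)^{-1}-(\wt H-i)^{-1}=-(H-i)^{-1}Q(\wt H-i)^{-1}
$$
is of trace class. Apply Lemma~\ref{lma.f1} to $\wt V$, and let $g$ be the vector given by its part (ii). By Proposition~\ref{prp.b1}(ii), $e^{itH}e^{-it\wt H}g$ has a limit. On the other hand,
\begin{multline*}
\norm{e^{itH}U(t)\psi-e^{itH}e^{-it\wt H}g}\\
\leq\norm{U(t)\psi-\wt U(t)\psi}+\norm{\wt U(t)\psi-e^{-it\wt H}\psi}+\norm{\psi-g}.
\end{multline*}
By \eqref{f6} and Lemma~\ref{lma.f1}, the upper limit of the right side is at most $3\eps$. Therefore
$$
\limsup_{t,t'\to\infty}\norm{e^{itH}U(t)\psi-e^{it'H}U(t')\psi}\leq6\eps.
$$
The left side does not depend on $\eps$, so it vanishes. Thus $\Omega_+$ exists.

\emph{Step 3: the remaining assertions.}
A strong limit of unitary operators is an isometry. By the first relation in \eqref{f1}, $Z_{t+s}-Z_t\to0$ strongly for every fixed $s$. Hence
$$
e^{isH}\Omega_+=\slim_{t\to\infty}e^{i(t+s)H}U(t+s)e^{isH_0}=\Omega_+e^{isH_0},
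$$
which completes (i).

For (ii), we have $e^{-itH}\Omega_+\psi=e^{-itH_0}Z_t\psi+o(1)$. If $\psi\in\calD$, then by \eqref{f1},
$$
\norm{(e^{i\abs x^2/(4t)}-1)Z_t\psi}\leq t^{-1/2}\norm{\abs xZ_t\psi}\to0.
$$
So the asymptotic formula follows from \eqref{f4} with $s=t$ and $u=Z_t\psi$. Its left side and its leading term are both isometric in $\psi$. Hence it extends from $\calD$ to all of $L^2(\bbR^2)$.
\end{proof}

\end{document}
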